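\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Sph}{\mathbb S}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}[1]{\left\langle#1\right\rangle}

\begin{document}

\title{{\bf On the convexity of Busemann's area\\ and the cotype of normed spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Busemann's theorem on intersection bodies says that the Hausdorff area of hyperplanes in a normed space is a convex density. We study its quantitative version in arbitrary codimension: is the $k$-dimensional Hausdorff density convex up to a factor $C^k$? We prove that a Banach space has this property, with $C$ independent of $k$, if and only if it has finite cotype. In every other Banach space the best factor lies between $(\log k)^{ck}$ and $(C\log k)^k$ for large $k$. As a consequence, no convex definition of volume is comparable with the Hausdorff measure, even up to factors exponential in the dimension.
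\end{abstract}

\section{Introduction and Notation}

Let $X$ be a real Banach space with unit ball $B_X$. We write $|A|$ for Lebesgue measure, $x\cdot y$ and $|x|$ for the Euclidean product and norm, $B_p^k$ for the unit ball of $\ell_p^k$, and $\kappa_k=|B_2^k|$. The letters $c,C$ stand for positive absolute constants, which may change from line to line.

A linear map $w:\R^k\to X$ determines the {\em simple $k$-vector} $[w]=we_1\wedge\dots\wedge we_k$. The {\em Busemann density} of $X$ is
$$\varphi([w])=\frac{\kappa_k}{|w^{-1}(B_X)|},$$
with $\varphi(0)=0$. This is the $k$-dimensional Hausdorff measure of the parallelotope $w([0,1]^k)$ in the metric of $X$. A density is {\em convex} if it extends to a norm on $\Lambda^kX$.

If $K\subset\R^n$ is a symmetric convex body, its {\em intersection body} $I\!K$ has radial function $u\mapsto|K\cap u^\perp|$. For $B_X=K$ and $k=n-1$, the density $\varphi$ is thus a multiple of the Minkowski functional of $I\!K$, and Busemann's theorem \cite{Bu} asserts that it is convex. Hensley \cite{He} showed that it is even Euclidean up to an absolute factor. Alfonseca and Kim \cite{AK} asked for quantitative forms of Busemann's theorem, and obtained them for bodies of revolution.

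Busemann conjectured that $\varphi$ is convex for every $k$; see \cite{AT,BI2} for the history. Burago and Ivanov \cite{BI2} proved this for $k=2$, and Vasilyev \cite{Va} studied codimension two in complex spaces. The Holmes--Thompson density, which lies between $c^k\varphi$ and $\varphi$ by the Blaschke--Santal\'o inequality and its reverse \cite{BM}, need not be convex \cite{BES}. Other definitions of volume, such as Gromov's mass$^*$ and the one of Bernig \cite{Be}, are always convex.

To measure convexity, let $b_k(X)$ be the least $b$ such that
\begin{equation}\label{eq:b}
\varphi(\sigma)\le b^k\sum_i\varphi(\sigma_i)\qquad\text{whenever }\sigma=\sum_i\sigma_i ,
\end{equation}
where the sum is finite and all the $k$-vectors are simple. Convexity means that $b_k(X)=1$. Under an isomorphism of distortion $d$, the number $b_k$ changes by a factor of at most $d$. The isomorphic form of Busemann's conjecture is therefore the assertion that $b_k$ is bounded. An example with $b_k>1$ does not decide this question, since the ratio of the two sides of \eqref{eq:b} keeps its $k$-th root when we pass to powers of the example.

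In this paper we determine the spaces in which $b_k$ is bounded. Recall that $X$ has {\em cotype} $q<\infty$, with constant $C_q$, if
$$\Big(\sum_i\|x_i\|^q\Big)^{1/q}\le C_q\,\E\Big\|\sum_i\varepsilon_ix_i\Big\|$$
for all finite families in $X$, where the $\varepsilon_i$ are independent random signs. Our main result, Theorem~\ref{thm:main}, is that
$$\sup_kb_k(X)<\infty\quad\Longleftrightarrow\quad X\text{ has finite cotype},$$
and that otherwise $c(\log k)^{1/200}\le b_k(X)\le C\log k$ for all large $k$.

In Section 2 we derive general upper bounds from classical results. In Section 3 we prove that in a space of finite cotype, every $k$-dimensional subspace is the range of a projection which increases $k$-dimensional areas at most exponentially.

The converse occupies the rest of the paper. In Sections 4 and 5 we prove an inequality for alternating forms. In Section 6 we deduce that $b_k$ is unbounded for cubes, which includes the failure of Busemann's conjecture for large $k$, and we prove the main theorem. There we also treat arbitrary definitions of volume, and show that a bound on $b_k$ for all $n$-dimensional spaces exists exactly when $\min(k,n/k)$ stays bounded.

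\section{Projections with small distortion of area}

Let $G$ be a standard Gaussian vector in $\R^k$. For a subspace $V$, let $G_V$ be the orthogonal projection of $G$ onto $V$, and $\gamma_V$ its law. For $w:\R^k\to X$ put $\ell(w)=\E\|wG\|$. Recall that $\ell(wA)\le\ell(w)$ for every Euclidean contraction $A$.

\begin{definition}
For a $k$-dimensional normed space $F$, let $m(F)$ be the minimum of $\ell(w)\,|w^{-1}(B_F)|^{1/k}$ over all isomorphisms $w:\R^k\to F$. A minimizer is called {\em optimal}.
\end{definition}

We use two known facts. The first is
\begin{equation}\label{eq:m}
c\le m(F)\le C\log(k+1).
\end{equation}
The left side is Jensen's inequality in polar coordinates. The right side follows from Urysohn's inequality and the estimate $MM^*\le C\log(k+1)$ of Figiel, Tomczak-Jaegermann and Pisier \cite[Theorems 2.5 and 3.11]{Pi2}.

The second is Pisier's theorem on regular $M$-ellipsoids \cite[Chapter 7]{Pi2}. Let $N(A,B)$ be the least number of translates of $B$ covering $A$. There is an absolute constant $C_0\ge1$ such that every symmetric convex body $K\subset\R^n$ has a centered ellipsoid $\mathcal E$ with
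\begin{equation}\label{eq:M}
\max\{N(K,t\mathcal E),\,N(\mathcal E,tK)\}\le e^{C_0n/t}\qquad\text{for all }t\ge1 .
\end{equation}
Note that $N(A\cap V,2B\cap V)\le N(A,B)$ for every subspace $V$, if $B$ is convex and symmetric.

The following lemma is the argument of Lewis \cite{Le}, read as a statement about areas.

\begin{lemma}\label{lem:lewis}
Let $E\subset X$ have dimension $k$, and let $w_0$ be optimal for $E$ with $\ell(w_0)=1$. Then
\begin{equation}\label{eq:lewis}
\tr A\le k\,\ell(w_0A)\qquad\text{for every }k\times k\text{ matrix }A.
\end{equation}
Moreover, there is a projection $\Pi$ of $X$ onto $E$ such that
$$\varphi(\Pi\sigma)\le\big(m(F)/m(E)\big)^k\varphi(\sigma)$$
for every $k$-dimensional $F\subset X$ and $\sigma\in\Lambda^kF$. In particular, $b_k(X)\le C\sup_Fm(F)$.
\end{lemma}
\begin{proof}
By optimality, $\det(I+sA)^{1/k}\le\ell(w_0+sw_0A)\le1+s\,\ell(w_0A)$ for small $s>0$. This gives \eqref{eq:lewis}. By the Hahn--Banach theorem there is $v:X\to\R^k$ such that $vw_0=I$ and $\tr(vw)\le k\,\ell(w)$ for all $w:\R^k\to X$. Choosing an orthogonal $O$ for which $vwO$ is positive semidefinite, we get
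$$|\det vw|^{1/k}\le\tr(vwO)/k\le\ell(w).$$
Put $\Pi=w_0v$. If $w$ is optimal for $F$, then $\varphi([w])=\kappa_k\ell(w)^k/m(F)^k$, while $\varphi(\Pi[w])=\kappa_k|\det vw|/m(E)^k$. This proves the second claim. Finally, if $\sigma=\sum\sigma_i$ spans $E$, then $\sigma=\sum\Pi\sigma_i$ in the line $\Lambda^kE$, so $\varphi(\sigma)\le\sum\varphi(\Pi\sigma_i)$.
\end{proof}

\begin{theorem}\label{thm:upper}
For every $X$ we have $b_k(X)\le C\log(k+1)$. If $\dim X=n\ge k$, then also $b_k(X)\le C(n/k)^2$.
\end{theorem}
\begin{proof}
The first bound follows from Lemma \ref{lem:lewis} and \eqref{eq:m}. For the second, use \eqref{eq:M} with $K=B_X$ and $t=n/k$. The volumes of $K\cap F$ and $\mathcal E\cap F$ differ by a factor of at most $(Ct)^k$ for every $k$-dimensional $F$, and the Euclidean density is convex.
\end{proof}

\section{Uniform bounds for spaces of finite cotype}

In this section we bound $m(F)$ in terms of the cotype of $F$. For cotype $2$ such a bound follows from the volume ratio theorem of Bourgain and Milman \cite{BM}, and for $K$-convex spaces from \cite[Theorem 3.11]{Pi2}. The argument below needs only some finite cotype.

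Let $F$ be a $k$-dimensional space of cotype $q$ with constant $C_q$. We identify $F$ with $\R^k$ by an optimal map, normalized so that $\E\|G\|=1$, and write $L$ for its unit ball. By \eqref{eq:lewis},
\begin{equation}\label{eq:sub}
\dim V/k\le\E\|G_V\|\le1\qquad\text{for every subspace }V.
\end{equation}
The first step is a small ball estimate in every subspace.

\begin{lemma}\label{lem:small}
Let $E\subset\R^k$ have dimension $j\ge1$, and put $\eta=j/(20k)$ and $\delta=\frac12(\eta/C_q)^q$. Then
$$\gamma_E(\eta L\cap E)\le\exp(-\eta^4\delta^2j/4).$$
\end{lemma}
\begin{proof}
Take a maximal family $V_1,\dots,V_N$ of mutually orthogonal subspaces of $E$ with $\dim V_i\le\delta j$ and $\E\|G_{V_i}\|>\eta$. The vectors $G_{V_i}$ are independent and symmetric, so cotype and \eqref{eq:sub} give $N^{1/q}\eta\le C_q$. Hence the orthogonal complement $E'$ of these subspaces in $E$ has dimension at least $j/2$. By maximality, $\E\|G_V\|\le\eta$ for every $V\subset E'$ with $\dim V\le\delta j$.

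Let $Y,Y'$ be independent standard Gaussian vectors in $E'$. For a symmetric operator $A$ on $E'$ with $0\le A\le I$ we have
\begin{equation}\label{eq:trace}
\E\|AY'\|\le2\eta+\frac{\tr A}{\eta\delta j}.
\end{equation}
Indeed, the left side is at most $1$, so we may assume that $\tr A\le\eta\delta j$. The eigenvectors with eigenvalue above $\eta$ then span a subspace $V$ of dimension at most $\delta j$, and $\E\|AY'\|\le\E\|G_V\|+\eta\,\E\|Y'\|\le2\eta$.

For $y\in E'$, let $y-Z(y)$ be the point of $\eta L\cap E'$ nearest to $y$ in the Euclidean metric. The map $Z$ is odd and $1$-Lipschitz, and it is the gradient of the convex function $|Z|^2/2$. Thus $0\le DZ\le I$ almost everywhere. The Gaussian inequality of Maurey and Pisier \cite[Theorem 2.2]{Pi1} states that
$$\E\|Z(Y)-\E Z(Y)\|\le\frac\pi2\,\E\|DZ(Y)Y'\|.$$
Together with \eqref{eq:sub} and \eqref{eq:trace}, it gives
$$10\eta\le\E\|Y\|\le\eta+\frac\pi2\Big(2\eta+\frac{\E\tr DZ(Y)}{\eta\delta j}\Big).$$
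Therefore, integrating by parts,
$$\eta^2\delta j\le\E\tr DZ(Y)=\E\,Y\cdot Z(Y)\le\big(j\,\E|Z(Y)|^2\big)^{1/2}.$$
Maurey's inequality \cite{Ma} says that $\E\exp(\operatorname{dist}(Y,A)^2/4)\le1/\gamma_{E'}(A)$ for measurable sets $A$. By Jensen's inequality we obtain $\gamma_{E'}(\eta L\cap E')\le\exp(-\eta^4\delta^2j/4)$. Among the slices of $\eta L\cap E$ parallel to $E'$, the central one has the largest Gaussian measure, and the lemma follows.
\end{proof}

\begin{theorem}\label{thm:cotype}
If $F$ is finite-dimensional and has cotype $q$ with constant $C_q$, then $m(F)$ is bounded by a number depending only on $q$ and $C_q$.
\end{theorem}
\begin{proof}
With our normalization, $m(F)=|L|^{1/k}$. Let $\mathcal E$ be the ellipsoid of \eqref{eq:M} for $L$, with semi-axes $a_1\ge\dots\ge a_k$. Fix $j$, and let $E$ be spanned by the first $j$ axes. With $\eta,\delta$ as in Lemma \ref{lem:small}, put
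$$\theta=\frac{\eta^4\delta^2}8,\qquad t=\frac{C_0k}{\theta j},\qquad\rho=\frac{\eta a_j}{2t}.$$
The ball of radius $a_j$ in $E$ lies in $\mathcal E$. So by \eqref{eq:M} the ball of radius $\rho$ in $E$ is covered by at most $e^{\theta j}$ translates of $\eta L\cap E$. By Anderson's inequality and Lemma \ref{lem:small}, each of them has measure at most $e^{-2\theta j}$. Hence
$$1-j/\rho^2\le\gamma_E(\rho B_2^k\cap E)\le e^{-\theta j}\le1-\theta/2 .$$
Thus $\rho^2\le2j/\theta$, and so $a_j\le D\sqrt k\,(k/j)^D$ with $D=D(q,C_q)$. Since $k^k/k!\le e^k$, we conclude that $|L|^{1/k}\le e^{C_0}|\mathcal E|^{1/k}\le CDe^D$.
\end{proof}

\section{Gaussian averages of alternating forms}

Let $S$ be a finite set. We identify a map $g:S\to\R^k$ with the linear map $z\mapsto(g(s)\cdot z)_{s\in S}$ from $\R^k$ to $\ell_\infty(S)$. The coordinates of $[g]$ are the numbers $\det(g(s_1),\dots,g(s_k))$. Note that $g(S)\subset B_1^k$ exactly when this linear map is a contraction from $\ell_\infty^k$.

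\begin{definition}
For $\tau\in\Lambda^k\R^S$, let $\|\tau\|$ be the minimum of $\sum|\lambda_i|$ over all representations $\tau=\sum\lambda_i[g_i]$ with $g_i(S)\subset B_1^k$. Let
$$\alpha_k=\sup\Big\{\|[f]\|/\sqrt{k!}\ :\ S\text{ finite},\ f:S\to B_2^k\Big\},\qquad\alpha_0=1.$$
\end{definition}

Our aim is to show that $\alpha_k^{1/k}\to0$. Multiplying $f$ by a function with values in $[0,1]$ does not increase $\|[f]\|$, and $\|[f]\|$ is continuous in $f$. So we may assume that $S\subset\Sph^{k-1}$, that any $k$ distinct points of $S$ are linearly independent, and that $f(x)=x$.

Fix such a set $S$. By duality there is a linear functional
$$\omega[g]=\sum_{\mathbf x\in S^k}c_{\mathbf x}\det(g(x_1),\dots,g(x_k))$$
with $|\omega(\tau)|\le\|\tau\|/\sqrt{k!}$ for all $\tau$ and $\omega[f]=\|[f]\|/\sqrt{k!}$. For a function $F$ on $S^k$ put
$$\Lambda(F)=\sum_{\mathbf x\in S^k}c_{\mathbf x}\det(x_1,\dots,x_k)F(\mathbf x).$$
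We have to bound $\Lambda(1)$. The coefficients have both signs and we do not control their size. The plan is to bound $\Lambda$ on certain determinants, and then, in Section 5, to combine these through exact identities.

Let $U$ be a matrix with $k$ columns and independent standard Gaussian entries, and put $p_l=(x_l,Ux_l)$. For a scalar function $\chi$ and $\R^j$-valued functions $h_1,\dots,h_j$ of the point $p$, define a function on $S^k$ by
$$D_\chi(h_1,\dots,h_j)=\E\sum_{l_1,\dots,l_j\ \text{distinct}}\det\big(h_1(p_{l_1}),\dots,h_j(p_{l_j})\big)\prod_{l\notin\{l_1,\dots,l_j\}}\chi(p_l).$$
All functions below are Borel.

\begin{lemma}\label{lem:gauss}
Let $U$ have $j=i+n$ rows, $1\le j\le k$, and write $Ux=(y,z)\in\R^i\times\R^n$. Let $g_1,\dots,g_i$ be functions of $(x,y)$, Lipschitz in $y$. Let $g'_1,\dots,g'_n$ be functions of $(x,y,z)$, uniformly Lipschitz in $z$. Let $\chi=\chi(x,y)\ge0$, and assume that $\chi+\sum|g_a|+\sum|g'_b|\le1$. Then
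$$\big|\Lambda D_\chi\big((\nabla_yg_a,0)_{a\le i},\,(0,\nabla_zg'_b)_{b\le n}\big)\big|\le\alpha_{k-j}.$$
\end{lemma}
\begin{proof}
Write $F=(F_1,\dots,F_j)=(g,g')$. Let $W$ be a $(k-j)\times k$ matrix whose rows are orthonormal and orthogonal to the rows $u_1,\dots,u_j$ of $U$. Put $\Delta=\det\binom UW$, so that $\E\Delta^2=k!/(k-j)!$, and
$$\tilde g(x)=\big(F(x,Ux),\ \chi(x,Ux)\,Wx\big)\in\R^k .$$
If $h(S)\subset B_1^{k-j}$, then $(F,\chi h)$ takes values in $B_1^k$. Moreover, $[(F,\chi h)]$ is linear in $[h]$. Since $|Wx|\le1$, it follows that $\|[\tilde g]\|\le\alpha_{k-j}\sqrt{(k-j)!}$. Hence $|\E\,\Delta\,\omega[\tilde g]|\le\alpha_{k-j}$.

It remains to identify this expectation. Tuples with a repeated point contribute nothing. For any other tuple, let $x_1^*,\dots,x_k^*$ be the dual basis. Expanding in the first $j$ coordinates, and using $\Delta\det(x^*_{l_1},\dots,x^*_{l_j},W)=\det(u_b\cdot x^*_{l_a})$, we get
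$$\Delta\det(\tilde g(x_1),\dots,\tilde g(x_k))=\det(x_1,\dots,x_k)\sum_{l_1,\dots,l_j\ \text{distinct}}\det(u_b\cdot x^*_{l_a})_{a,b}\prod_aF_a(p_{l_a})\prod_{\text{other }l}\chi(p_l).$$
Expand $\det(u_b\cdot x^*_{l_a})$ over permutations and take expectations. Moving $u_b$ in the direction $x_l^*$ changes the $b$-th coordinate of $Ux_l$ and no other coordinate of $Ux_1,\dots,Ux_k$. So Gaussian integration by parts removes the factor $u_b\cdot x^*_{l_a}$ and replaces $F_a$ by $\partial_bF_a$. A permutation which matches some $a\le i$ with some $b>i$ gives zero, because $g_a$ does not depend on $z$. The other permutations involve only the derivatives $\nabla_yg_a$ and $\nabla_zg'_b$, and they add up to the function $D_\chi$ in the statement.
\end{proof}

For example, let $i=j=k$, $\chi=0$ and $g_a=\frac1k\max(-1,\min(y_a,1))$. Then $D_\chi$ is the constant $k!\,(p_0/k)^k$, where $p_0$ is the Gaussian measure of $[-1,1]$. Therefore
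\begin{equation}\label{eq:start}
\alpha_k\le C^k .
\end{equation}

We want to allow arbitrary bounded vector fields in addition to gradients. This requires truncating Gaussian variables, and the next lemma controls the error. It is a weak form of the bound for fractional block sensitivity in terms of degree, see \cite{NS,ABK,AB}. The use of Markov's inequality comes from Nisan and Szegedy \cite{NS}.

\begin{lemma}\label{lem:rare}
Let $\Omega$ be a measurable space, and let $Y_s$, $s\in\Omega$, be uniformly bounded subsets of a Euclidean space. Let $\mathcal A$ be the set of measurable maps $a$ with $a(s)\in Y_s$ for all $s$. Let
$$T(a)=\int_{\Omega^n}F(a(s_1),\dots,a(s_n))\,d\nu,\qquad M=\sup_{\mathcal A}|T|,$$
where $F$ is continuous and $\nu$ is a finite signed measure. If $a\in\mathcal A$, and $a'$ is a jointly measurable random element of $\mathcal A$ with $\Prob(a'(s)\ne a(s))\le p$ for every $s$, then
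$$|\E T(a')-T(a)|\le Cn^2\sqrt p\,M .$$
\end{lemma}
\begin{proof}
Let $\delta(p)$ be the supremum of the left side over all such $a,a'$. Since $\nu$ is finite, $\delta(p)\to0$ as $p\to0$. Let $p=2^{-m}$, $N=2^m$ and $d=m+2$, and take independent copies $a^1,\dots,a^N$ of $a'$. Put $J(s)=\{l:a^l(s)\ne a(s)\}$. For $I\subset\{1,\dots,N\}$ define $a_I\in\mathcal A$ as follows. If $J(s)$ has at most $d$ elements and meets $I$, let $a_I(s)=a^l(s)$ with $l=\min(I\cap J(s))$. Otherwise let $a_I(s)=a(s)$.

Fix the copies, and let $P(t)$ be the mean of $T(a_I)$ when each index belongs to $I$ independently with probability $t$. Each value $a_I(s)$ depends on at most $d$ indices. So $P$ is a polynomial of degree at most $nd$, bounded by $M$ on $[0,1]$. Markov's inequality for polynomials gives
$$\Big|\sum_{l=1}^N\big(T(a_{\{l\}})-T(a)\big)\Big|=|P'(0)|\le2n^2d^2M.$$
By symmetry, $|\E T(a_{\{1\}})-T(a)|\le2n^2d^2M2^{-m}$.

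Now condition on $a^1$. We can have $a_{\{1\}}(s)\ne a^1(s)$ only if $J(s)$ contains at least $d$ indices other than $1$. This has probability at most $(Np)^d/d!\le2^{-m-1}$. Hence
$$\delta(2^{-m})\le2n^2(m+2)^22^{-m}M+\delta(2^{-m-1}).$$
Summing over $m$ and using the monotonicity of $\delta$ proves the lemma.
\end{proof}

From now on $r$ is an integer larger than a suitable absolute constant, and
\begin{equation}\label{eq:setting}
k\ge e^{r^3},\qquad\Gamma=\max_{1\le j\le3r}\alpha_{k-j}.
\end{equation}
The matrix $U$ has $3r$ rows, so our functions depend on $(x,y)\in S\times\R^{3r}$. In a determinant of size $j$, the symbol $\nabla$ is the gradient in the first $j$ coordinates of $y$.

\begin{lemma}\label{lem:fields}
Let $1\le j\le3r$. Let $\chi\ge0$, let $g_1,\dots,g_j$ be Lipschitz in $y$, and let $A_1,\dots,A_j$ take values in $\R^j$. If $\chi+\sum(|g_a|+|A_a|)\le1$, then
$$|\Lambda D_\chi(\nabla g_1+A_1,\dots,\nabla g_j+A_j)|\le(C\log r)^{j/2}\,\Gamma .$$
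\end{lemma}
\begin{proof}
Multilinearity and the Laplace expansion give at most $4^j$ terms. In each of them, $i$ rows are gradients in a set $J$ of $i$ coordinates, and the other $n=j-i$ rows are vector fields restricted to the remaining coordinates. Consider one term, and condition on the rows of $U$ outside $J$. After relabelling, all the functions depend on $(x,y)\in\Omega=S\times\R^i$, and the term is
$$T(A)=\Lambda D_\chi\big((\nabla_yg_a,0)_{a\le i},\,(0,A_b)_{b\le n}\big).$$
If $n=0$, Lemma \ref{lem:gauss} applies. Otherwise keep $\chi$ and the $g_a$ fixed, and let $M$ be the supremum of $|T|$ over all $A:\Omega\to(\R^n)^n$ with $\sum|A_b|\le1-\chi-\sum|g_a|$. We are in the setting of Lemma \ref{lem:rare}, and $M<\infty$.

Given such an $A$ and $\lambda\ge1$, let $g'_b(x,y,z)$ be $A_b\cdot z/\lambda$ truncated to the interval $[-|A_b|,|A_b|]$. Let $V$ be a new Gaussian $n\times k$ matrix, and put
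$$A_b^V(x,y)=\lambda\nabla_zg'_b(x,y,Vx)=A_b(x,y)\,\mathbf 1\{|A_b(x,y)\cdot Vx|<\lambda|A_b(x,y)|\}.$$
Lemma \ref{lem:gauss} gives $|\E T(A^V)|\le\lambda^n\Gamma$. At any given point of $\Omega$, the maps $A^V$ and $A$ differ with probability at most $ne^{-\lambda^2/2}$. So for $\lambda=C\sqrt{\log r}$, Lemma \ref{lem:rare} gives $|T(A)-\E T(A^V)|\le M/2$. Taking the supremum over $A$, we get $M\le2\lambda^n\Gamma$.
\end{proof}

Finally we pass to the empirical measure $\mu=\frac1k\sum_l\delta_{p_l}$. We write $\mu(h)=\int h\,d\mu$. For a function $F$ of $\mu$, the notation $\Lambda(F)$ means $\Lambda(\E_UF(\mu))$.

\begin{lemma}\label{lem:emp}
Let $1\le j\le3r$ and $N\ge1$. Let $\psi,g_1,\dots,g_j$ be $C^1$ in $y$, with $\psi$ and all their gradients bounded by $N$. If $\sum(|g_a|+|A_a|)\le\psi$, then
$$\Big|\Lambda\Big(\det\big(\mu(\nabla g_a+A_a)\big)_{a\le j}\,e^{-\mu(\psi)}\Big)\Big|\le\Big((C\log r)^{j/2}+\frac{(CrN)^{12r}}k\Big)\Gamma .$$
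\end{lemma}
\begin{proof}
Put $h_a=\nabla g_a+A_a$ and $\chi=e^{-(\psi+1)/k}$. Since $\chi(1+\psi/k)\le1$, Lemma \ref{lem:fields} applies to $\chi g_a/k$ and $\chi A_a/k$. It gives $|\Lambda D_1|\le(C\log r)^{j/2}\Gamma$, where
$$D_1=D_\chi\Big(\Big(\frac\chi k\Big(h_a-\frac{g_a\nabla\psi}k\Big)\Big)_{a\le j}\Big).$$
The function that we have to estimate is $e$ times
$$D_2=\E\sum_{l_1,\dots,l_j}\det\big(h_a(p_{l_a})/k\big)_{a\le j}\prod_{l=1}^k\chi(p_l),$$
where the indices may now coincide. Expand the determinants, and sort the terms of $D_2$ according to which indices are equal. The terms with distinct indices cancel against the terms of $D_1$ without $\nabla\psi$. Thus $D_2-D_1$ is a sum of at most $j!\,(j^j+2^j)$ expressions
$$\frac1kD_\chi\Big(\frac{\chi\eta_1}ke_1,\dots,\frac{\chi\eta_i}ke_i\Big),\qquad1\le i\le j,\quad\prod_b\|\eta_b\|_\infty\le(2N^2)^j,$$
with scalar functions $\eta_b$. As $\chi(1+1/k)\le1$, Lemma \ref{lem:fields} applies to each of them after the $\eta_b$ are rescaled to have supremum $1/j$. Summing, we obtain $|\Lambda(D_2-D_1)|\le(CrN)^{12r}\Gamma/k$.
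\end{proof}

\section{Alternating forms in high dimension}

We keep the assumption \eqref{eq:setting}. In the next two lemmas all functions depend only on the first $r$ coordinates of $y$, so we regard $\mu$ as a probability measure on $\R^r$.

Let $(\Xi,\nu)$ be a non-zero finite measure space. Let $\Phi_\xi:\R^r\to[e^{-r},e^r]$, $\xi\in\Xi$, be a measurable family of $C^1$ functions with $|\nabla\Phi_\xi|\le e^r$. Put
$$Q_\xi=\sqrt{\mu(\Phi_\xi)},\qquad\av{h}_\xi=\frac{\mu(h\Phi_\xi)}{\mu(\Phi_\xi)},\qquad B=\int Q_\xi\,d\nu(\xi).$$

\begin{definition}
A matrix function $M$ of $\mu$ is {\em admissible} for this family if
$$M=\E\int Q_\xi\,\av{\theta\,\nabla\log\Phi_\xi+a}_\xi\otimes\av{b}_\xi\,d\nu(\xi).$$
Here $\theta=\theta(\xi)\in[-1,1]$, and $a=a(\xi,y)$ and $b=b(\xi,y)$ lie in $B_2^r$. They do not depend on $\mu$, but may depend on an auxiliary random variable, over which $\E$ is taken.
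\end{definition}

Admissible matrices form a symmetric convex set. We produce their determinants from Lemma~\ref{lem:emp} by adding up the $\Phi_\xi$ with stable Poisson weights, as in Ruelle's description of the random energy model \cite{Ru}.

\begin{lemma}\label{lem:poisson}
If $M$ is admissible, $\eta:\R^r\to[0,1]$ and $0\le j\le r$, then
$$\big|\Lambda\big(\mu(\eta)^j\det(rM/B)\big)\big|\le(C\log r)^{3r/2}\,\Gamma .$$
\end{lemma}
\begin{proof}
For $\lambda>0$ take a Poisson process $(s_i,\xi_i)$ on $(0,\infty)\times\Xi$ with intensity $\frac\lambda{2\sqrt\pi}s^{-3/2}ds\,d\nu$. Mark each point independently with a random sign $\varepsilon_i$ and a copy of the auxiliary variable. This determines $\Phi_i,\theta_i,a_i,b_i$. Since $\sum s_i<\infty$ almost surely, we can put
$$\psi=\sum s_i\Phi_i,\qquad g=\sum\varepsilon_is_i\theta_i\Phi_i,\qquad A=\sum\varepsilon_is_ia_i\Phi_i,\qquad A'=\sum\varepsilon_is_ib_i\Phi_i .$$
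For $q>0$ we have
$$\int_0^\infty(1-e^{-sq})\frac{s^{-3/2}ds}{2\sqrt\pi}=\sqrt q,\qquad\int_0^\infty s^2e^{-sq}\,\frac{s^{-3/2}ds}{2\sqrt\pi}=\frac1{4q^{3/2}} .$$
The first formula gives $\E e^{-\mu(\psi)}=e^{-\lambda B}$. In the next expectation, averaging over the signs leaves only the diagonal terms. The Mecke formula \cite[Theorem 4.1]{LP} then gives
$$\E\big[\mu(\nabla g+A)\otimes\mu(A')\,e^{-\mu(\psi)}\big]=\tfrac\lambda4\,Me^{-\lambda B}.$$
Take $r$ independent copies of the construction, let $\Psi=\psi_1+\dots+\psi_r$, and put
$$F=\det\big(\mu(\nabla g_a+A_a)\big)_{a\le r}\ \det\big(\mu(A'_a)\big)_{a\le r}\ \mu(\eta)^j\,e^{-\mu(\Psi)}.$$
Expanding both determinants and using independence, we find for every fixed $\mu$ that
$$\E F=r!\,(\lambda/4)^re^{-r\lambda B}\mu(\eta)^j\det M.$$
Consequently
\begin{equation}\label{eq:exact}
\int_0^\infty\E F\,\frac{d\lambda}\lambda=\frac{r!\,(r-1)!}{(4r^2)^r}\,\mu(\eta)^j\det(rM/B),
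\end{equation}
and the numerical factor is at least $c^r$.

Now fix the $r$ processes, and let $Z$ be the sum of all their weights $s_i$. Then $e^{-r}Z\le\Psi\le e^rZ$ and $\sum(|g_a|+|A_a|+|A'_a|)\le3\Psi$. The function $F$ is $e^{-\mu(\Psi)}$ times one block-diagonal determinant of size $2r+j$. Divide its first $2r$ rows by $6$, and divide the row $A'_1$ also by $\min(1,e^rZ)$. Lemma \ref{lem:emp} then applies with $N=e^rZ+r+1$, and with
$$\Psi-\tfrac12e^{-r}Z+r+1\ \ge\ \tfrac12\Psi+r+1$$
in the place of $\psi$. We obtain
$$|\Lambda(F)|\le C^r\min(1,e^rZ)\exp\big(-\tfrac12e^{-r}Z\big)\Big((C\log r)^{3r/2}+\frac{(CrN)^{12r}}k\Big)\Gamma .$$
The law of $Z/\lambda^2$ does not depend on $\lambda$. So taking the expectation and integrating against $d\lambda/\lambda$ amounts to integrating the right side against $dZ/(2Z)$. We have
$$\int_0^\infty\min(1,e^rZ)\exp\big(-\tfrac12e^{-r}Z\big)\frac{dZ}Z\le Cr.$$
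With the extra factor $(CrN)^{12r}$, this integral is at most $e^{Cr^2}\le k$. The lemma now follows from \eqref{eq:exact}. Fubini's theorem applies because $|F|\le(2e^rZ)^{2r}\exp(-e^{-r}Z)$.
\end{proof}

Next we choose the family so that a large multiple of $BI/r$ is essentially admissible. The functions $\Phi$ will follow a path whose endpoints differ by a very large constant factor, although each step along the path is a moderate multiple of an admissible matrix.

\begin{lemma}\label{lem:path}
Let $\eta$ be the indicator of the ball $\{|y|^2\le r\log r\}$. There are a family $(\Phi_\xi)$, admissible matrices $M_1,M_2$, and a number $\beta\ge c\,r^{1/6}/\log r$ such that, for every $\mu$,
$$\beta\,\mu(\eta)\,B\,\frac Ir=\mu(\eta)M_1+M_2 .$$
\end{lemma}
\begin{proof}
Put $t=r^{1/6}$, $H=t^3=\sqrt r$ and $R=\sqrt{r\log r}$. For $m\in\R$, $v\in\R^r$ and $\delta>0$ let
$$\Phi(y)=\exp\Big(H\sin\vartheta-\frac{H|y|^2}{R^2}\Big)+\delta,\qquad\vartheta=m+\frac{v\cdot y}{t^2}.$$
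We take $v=\rho u$ with $u\in\Sph^{r-1}$, and let $(m,\rho,\delta)$ depend on $s\in[0,4]$ as follows:
$$\begin{array}{c|ccc}
s&m&\rho&\delta\\ \hline
{[0,1]}&-\pi/2&s&e^{-3H}\\
{[1,2]}&\pi(s-3/2)&1&e^{-3H}\\
{[2,3]}&\pi/2&3-s&e^{-3H}\\
{[3,4]}&\pi/2&0&e^{-3H+2H(s-3)}
\end{array}$$
Thus $\xi=(s,u)$. We take $d\nu=e^{-Hs/4}ds\,du$, where $du$ is the uniform probability on the sphere, and write $B_s=\int Q_{s,u}\,du$. The function $\Phi$ at $s=4$ is $e^{2H}$ times the function at $s=0$. Hence $B_4=e^HB_0$, and integration by parts has no boundary term:
\begin{equation}\label{eq:loop}
\frac H4\,B=\int_0^4e^{-Hs/4}\,B_s'\,ds .
\end{equation}

Put $\zeta=1-\delta/\Phi$. Since $0\le\zeta\le\min(1,e^{4H-H|y|^2/R^2})$, we have
\begin{equation}\label{eq:zeta}
\zeta|y|^2\le8R^2,\qquad\zeta|y|\le3R .
\end{equation}
Also,
\begin{equation}\label{eq:grad}
\nabla_y\log\Phi=\zeta\,\big(t\cos\vartheta\;v-2Hy/R^2\big).
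\end{equation}
In particular, the family satisfies the required bounds on $\Phi$ and $\nabla\Phi$. With $Y=(1,y/t^2)$, the derivatives of $Q=\sqrt{\mu(\Phi)}$ in the variables $(m,v)$ are
\begin{equation}\label{eq:hess}
\begin{split}
\nabla Q&=\tfrac12Q\av{\zeta H\cos\vartheta\;Y},\\
\nabla^2Q&=\tfrac12Q\av{\zeta(H^2\cos^2\vartheta-H\sin\vartheta)\,Y\otimes Y}-\tfrac14Q\av{\zeta H\cos\vartheta\;Y}\otimes\av{\zeta H\cos\vartheta\;Y}.
\end{split}
\end{equation}
Let $P$ be the orthogonal projection onto $u^\perp$. We will use the divergence theorem on the sphere: for a $C^1$ vector field $V$,
\begin{equation}\label{eq:div}
(r-1)\int u\cdot V(u)\,du=\int\tr\big(P\,DV(u)\big)\,du .
\end{equation}
For fixed $s$, say that a matrix function has {\em size at most $K$} if it equals $K\,\E\int Q\av{\theta\nabla\log\Phi+a}\otimes\av b\,du$, with $\theta,a,b$ as in the definition of admissibility. Sizes are subadditive.

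\medskip\noindent{\em The intervals $[0,1]$ and $[2,3]$.} By \eqref{eq:div},
$$B_s'=\pm\int u\cdot\nabla_vQ\,du=\pm\frac\rho{r-1}\int\tr(P\,\nabla_v^2Q)\,du .$$
By \eqref{eq:hess} and \eqref{eq:zeta} this has the form $\int Q\big(\av h+\av a\cdot\av b\big)du$, where $\sup|h|$ and $\sup|a|\cdot\sup|b|$ are at most
$$CH^2t^{-4}R^2/r=Ct^2\log r.$$
Write $\av h=\av{he_1}\cdot\av{e_1}$. For a uniform random orthogonal matrix $O$ we have
$$\E\av{Oa}\otimes\av{Ob}=\big(\av a\cdot\av b\big)I/r.$$
Therefore $B_s'I/r$ has size at most $Ct^2\log r$.

\medskip\noindent{\em The interval $[1,2]$.} Here $v=u$ and $B_s'=\pi\int\partial_mQ\,du$. Applying \eqref{eq:div} to the fields $\partial_mQ\;u_ie_j$, we get
$$\frac Ir\int\partial_mQ\,du=\int\partial_mQ\;u\otimes u\,du-\frac1r\int u\otimes P\nabla_v\partial_mQ\,du .$$
By \eqref{eq:hess} and \eqref{eq:zeta}, the last term has size at most $CH^2t^{-2}R/r=Ct\sqrt{\log r}$. In the first term on the right we use the gradient \eqref{eq:grad}:
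$$\partial_mQ\;u=\tfrac12Q\av{\zeta H\cos\vartheta\;u}=\tfrac12t^2Q\av{\nabla\log\Phi+2H\zeta y/R^2}.$$
Since $|2H\zeta y/R^2|\le6H/R\le6$, this term has size at most $Ct^2$.

\medskip\noindent{\em The interval $[3,4]$.} Here $B_s'=H\delta/Q$, so $\mu(\eta)B_s'=Q\av{H\delta\eta/\Phi}$. On the support of $\eta$ we have $\Phi\ge1$, and $H\delta\le He^{-H}\le1$. Using $O$ as above, we see that $\mu(\eta)B_s'I/r$ has size at most $1$.

\medskip
Now multiply \eqref{eq:loop} by $\mu(\eta)I/r$ and divide by $Ct^2\log r$. The interval $[0,3]$ gives $\mu(\eta)M_1$, the interval $[3,4]$ gives $M_2$, and $\beta=H/(4Ct^2\log r)$.
\end{proof}

The two lemmas combine into a recursion for $\alpha_k$.

\begin{theorem}\label{thm:alpha}
For all sufficiently large $k$ we have $\alpha_k\le(\log k)^{-k/170}$.
\end{theorem}
\begin{proof}
Assume \eqref{eq:setting}, and let $\eta,\beta,M_1,M_2$ be as in Lemma \ref{lem:path}. Write
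$$\det\big(r(sM_1+M_2)/B\big)=\sum_{i=0}^rs^id_i(\mu).$$
For $s\in[-1,1]$ the matrix $(sM_1+M_2)/2$ is admissible. So for each $j\le r$, Lemma \ref{lem:poisson} bounds the polynomial $\sum_is^i\Lambda(\mu(\eta)^jd_i)$ on $[-1,1]$. The coefficients of a polynomial of degree at most $r$ are at most $C^r$ times its maximum there. Thus $|\Lambda(\mu(\eta)^jd_j)|\le(C\log r)^{3r/2}\Gamma$. By Lemma \ref{lem:path}, $\sum_j\mu(\eta)^jd_j=\beta^r\mu(\eta)^r$. Hence
\begin{equation}\label{eq:one}
|\Lambda(\mu(\eta)^r)|\le\big(Cr^{-1/6}\log^{5/2}r\big)^r\,\Gamma .
\end{equation}

Next we remove $\eta$. For $a:S\to[0,1]$ let $T(a)=\Lambda\big((\frac1k\sum_la(x_l))^r\big)$. Lemma \ref{lem:emp}, with $\psi=r$ and the vector fields $ae_1,\dots,ae_r$, gives $|T|\le(C\log r)^{r/2}\Gamma$. The random function $x\mapsto\eta(Ux)$ differs from $1$ at any given point with probability at most $2^{r/2}r^{-r/4}$, because $\E e^{|G|^2/4}=2^{r/2}$ in $\R^r$. By Lemma \ref{lem:rare},
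\begin{equation}\label{eq:two}
|\Lambda(1)-\Lambda(\mu(\eta)^r)|\le\big(Cr^{-1/8}\log^{1/2}r\big)^r\,\Gamma .
\end{equation}
For large $r$, \eqref{eq:one} and \eqref{eq:two} give $\Lambda(1)\le r^{-r/9}\Gamma$. Taking the supremum over $S$, we obtain
$$\alpha_k\le r^{-r/9}\max_{1\le j\le3r}\alpha_{k-j}\qquad\text{whenever }k\ge e^{r^3}.$$
Given a large $k$, fix $r=\lfloor\log^{1/3}(k/2)\rfloor$, and iterate this inequality until the index falls below $k/2$. This takes at least $k/(6r)$ steps. By \eqref{eq:start}, $\alpha_k\le C^kr^{-k/54}$, which proves the theorem.
\end{proof}

\section{Sections of the cube and spaces without cotype}

\begin{theorem}\label{thm:cube}
If $k$ is large enough and $n\ge5^k$, then $b_k(\ell_\infty^n)>(\log k)^{1/200}$.
\end{theorem}
\begin{proof}
Let $S$ be a $\frac12$-net of $\Sph^{k-1}$ with at most $5^k$ points, and let $f(x)=x$. As a linear map into $\ell_\infty(S)$, it satisfies $\frac12|z|\le\|fz\|_\infty\le|z|$. So $\varphi([f])\ge2^{-k}$. By the definition of $\alpha_k$,
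\begin{equation}\label{eq:decomp}
[f]=\sum\lambda_i[g_i],\qquad\sum|\lambda_i|\le\sqrt{k!}\,\alpha_k,
\end{equation}
where the $g_i:\ell_\infty^k\to\ell_\infty(S)$ are contractions. Then $\varphi([g_i])\le2^{-k}\kappa_k$. Since $\kappa_k\sqrt{k!}\le C^k$, we get $b_k(\ell_\infty(S))\ge c\,\alpha_k^{-1/k}$. It remains to apply Theorem \ref{thm:alpha}, and to note that $b_k$ does not decrease when the space is enlarged.
\end{proof}

The main result now follows.

\begin{theorem}\label{thm:main}
For a real Banach space $X$ the following are equivalent.
\begin{itemize}
\item[\rm(a)] $X$ has finite cotype.
\item[\rm(b)] There is $D$ such that, for every $k$, every $k$-dimensional subspace of $X$ is the range of a projection $\Pi$ with $\varphi(\Pi\sigma)\le D^k\varphi(\sigma)$ for all simple $k$-vectors $\sigma$.
\item[\rm(c)] $\sup_kb_k(X)<\infty$.
\end{itemize}
If these conditions fail, then $c(\log k)^{1/200}\le b_k(X)\le C\log k$ for all large $k$.
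\end{theorem}
\begin{proof}
Condition (a) implies (b) by Theorem \ref{thm:cotype}, Lemma \ref{lem:lewis} and \eqref{eq:m}. Condition (b) implies (c) as at the end of the proof of Lemma \ref{lem:lewis}.

Suppose that $X$ has no finite cotype. By the Maurey--Pisier theorem \cite{MP}, it contains for every $n$ a subspace at Banach--Mazur distance at most $2$ from $\ell_\infty^n$. Hence $b_k(X)\ge\frac12b_k(\ell_\infty^n)$ for all $n$. Theorems \ref{thm:cube} and \ref{thm:upper} give the stated bounds, and in particular (c) fails.
\end{proof}

The obstruction cannot be avoided by a moderate change of the notion of volume. A {\em definition of $k$-volume} assigns a Haar measure to every $k$-dimensional normed space, so that linear contractions do not increase volume and Euclidean space has Lebesgue measure. It is {\em convex} if it induces a convex $k$-density on every finite-dimensional normed space. The Hausdorff measure gives volume $\kappa_k$ to every unit ball.

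\begin{theorem}\label{thm:volumes}
For large $k$, every convex definition of $k$-volume gives the unit ball of $\ell_\infty^k$ a volume of at least $(\log k)^{k/200}\kappa_k$.
\end{theorem}
\begin{proof}
Let $V$ be this volume. In \eqref{eq:decomp}, the induced density is at least $2^{-k}$ on $[f]$ and at most $2^{-k}V$ on each $[g_i]$. Convexity gives $1\le V\sqrt{k!}\,\alpha_k\le C^k\alpha_kV/\kappa_k$, and Theorem \ref{thm:alpha} applies.
\end{proof}

\begin{remark}
Let $b(n,k)$ be the supremum of $b_k$ over $n$-dimensional spaces. Then $b(n,k)$ is bounded on a set of pairs $(n,k)$ if and only if $\min(k,n/k)$ is bounded on it. One direction is Theorem \ref{thm:upper}. For the other, fix a large $k_0$, and let $k\ge k_0$ and $n\ge5^{k_0}k$. Write $k=sk_0+d$ with $0\le d<k_0$, so that $sk_0\ge k/2$. Take the exterior product of $s$ copies of the example in Theorem \ref{thm:cube} for $k_0$ and of $d$ coordinate vectors, all on disjoint sets of coordinates. The sections involved are Cartesian products, so their volumes multiply. Hence $b_k(\ell_\infty^n)\ge(\log k_0)^{1/400}$.
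\end{remark}

\begin{remark}
Let $D$ be a flat $k$-cube in a finite-dimensional normed space. Burago and Ivanov \cite[Theorem 3]{BI1} (see also \cite[Theorem 1.1]{DLY}) proved that the infimal area of integral currents with boundary $m\,\partial D$, divided by $m$, tends to the convex envelope of $\varphi$ at the $k$-vector of $D$. So by Theorem \ref{thm:cube} there are $D\subset\ell_\infty^n$, an integer $m$, and an integral current with boundary $m\,\partial D$ whose Hausdorff area is less than $(\log k)^{-k/200}$ times that of $mD$. The norm on the plane of $D$ can be made Euclidean. For this, replace the unit ball by the convex hull of $\frac12B_\infty^n$ and $f(B_2^k)$; this changes $\varphi$ by a factor of at most $2^k$, which Theorem \ref{thm:alpha} absorbs.

The argument gives no control of $m$. It does not decide whether a flat disc of multiplicity one minimizes Hausdorff area, nor whether $\varphi$ is convex for small $k\ge3$. The exponent $1/200$ is not optimal.
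\end{remark}

\end{document}
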